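# Resampling from a Pool of Linear Size: A Kannan–Lovász–Simonovits Inequality for Matroids

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many independent proposals are needed to refresh a random set by importance resampling. The main example is a random basis $S$ of a matroid of rank $k$, with marginals $\pi_j=\mathbb P(j\in S)$. We prove that every set function $h$ satisfies
$$\operatorname{Var}h(S)\le C\sum_j\pi_j\,\mathbb E\big(h(S\cup\{j\})-h(S)\big)^2$$
with a universal constant $C$. This is a discrete form of the Kannan–Lovász–Simonovits inequality. It holds whenever $S$ and its complement both have log-concave generating polynomials. As a consequence, resampling from a pool of $O(k)$ elements has constant relaxation time for every matroid. Earlier results needed pools of order $k^2$, or assumed negative dependence and lost logarithmic factors. We also determine the relaxation time of the bases-exchange walk of every matroid up to a universal factor. Finally, we show that the inequality can fail by a factor of order $\sqrt k$ if only the polynomial of $S$ is log-concave.

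## 1 Introduction

Many sampling problems ask for a small random subset $S$ of a large ground set $[n]=\{1,\dots,n\}$. Examples are a forest in a dense graph and a linearly independent family of rows of a tall matrix. If $S$ has $k\ll n$ elements and many samples are needed, one would like to avoid inspecting all $n$ elements for each sample.

Importance resampling (Rubin, 1987) offers a way to do so. One draws a pool of independent proposals and selects $S$ inside the pool, with weights that correct for the proposal distribution. Thams et al. (2021) use this idea for testing under distributional shifts. They select $k$ *distinct* points with probability proportional to the *product* of their importance weights. They then show that the normalizing constant concentrates if the pool is much larger than $k^2$. We apply the same rule to targets with dependent elements, and keep the current set in the pool. This gives a Markov chain whose stationary distribution is the target. Our pools have size $O(k)$, so the normalizing constant need not concentrate. We use it instead as a probability density on the space of pools.

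In the literature on sampling algorithms, the reduction to a small pool is called intermediate sampling (Dereziński, 2019) or domain sparsification. Anari and Dereziński (2020) call a random set isotropic if its marginals are equal. They show that, given the marginals, pools of order $k^2$ suffice for all distributions with log-concave generating polynomials; see also Anari et al. (2022a). Anari et al. (2022b) single out the question of how fast one can sample in isotropic position. For strongly Rayleigh distributions, they reduce the pool to nearly linear size, with a number of rounds that is polylogarithmic in $n$. Their proof uses negative correlation, which fails for general matroids (Seymour and Welsh, 1975).

Anari et al. (2022b) present their theorem as an analogue, in spirit, of the conjecture of Kannan, Lovász and Simonovits (1995), abbreviated KLS. That conjecture says that linear functions determine the spectral gap of a log-concave density up to a *universal constant*. Its literal discrete counterpart is the following question.

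> Do the indicators $1\{j\in S\}$ determine the spectral gap of the resampling chain up to a universal constant?

To our knowledge, this has been open both for matroids and for general log-concave polynomials. We show that the answer is yes in the first case and no in the second.

In the literature on matroids, Anari et al. (2019) prove that the bases-exchange walk has relaxation time at most $k$. Cryan et al. (2021) and Anari et al. (2021) give entropy and mixing bounds, and Ercan (2026) gives further functional inequalities. For the chain that first adds an element and then removes one, the bound of Anari et al. (2019) becomes $n-k$, however small the marginals are. For integer-valued variables, Poincaré inequalities weighted by the mean were studied by Daly and Johnson (2013).

In convex geometry, Song and Zhang (2026) and Bizeul, Klartag and Lehec (2026) approach KLS by deriving a spectral gap from a curvature inequality and bounds on Appell polynomials. We borrow their scheme of repeatedly differentiating an eigenfunction and partially symmetrizing the resulting tensors. We prove the version that we need in full. Our new ingredients are the two discrete inputs to the scheme, both of which come from product-weight resampling.

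We make three contributions. First, we prove a dimension-free Poincaré inequality for a class of random sets that includes all weighted matroid bases. Second, we find the relaxation times of two resampling chains, up to a universal factor, for every choice of proposal probabilities. Third, we show that these results do not extend to all log-concave polynomials. Like KLS itself, our results concern spectral gaps. They do not give optimal mixing times from a worst-case start.

Section 2 defines the chains, and Section 3 gives applications. Section 4 states the theorems, and Section 5 lists open questions. Proofs are deferred to Appendix A.

## 2 Resampling random sets from a pool

### 2.1 Target distributions

Let $S$ be a random subset of $[n]$ whose law $\mu$ is not a point mass. Put $\pi_j=\mathbb P(j\in S)$ and $\mathcal J=\{j:0<\pi_j<1\}$. We call $\mu$ *$k$-homogeneous* if $|S|=k$ almost surely. With $z^s=\prod_{j\in s}z_j$, the generating polynomials of $S$ and of its complement are
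$$g(z)=\sum_s\mu(s)z^s,\qquad \bar g(z)=\sum_s\mu(s)z^{[n]\setminus s}.$$
For $w\in[0,\infty)^n$ with $g(w)>0$, define the reweighted law $\mu^w(s)=\mu(s)w^s/g(w)$.

### 2.2 Pools and importance weights

Fix proposal probabilities $q\in(0,1]^n$. The *pool chain* moves from $S$ to $S'$ as follows.

**Algorithm 1 (Resampling from a pool).**

1. Draw a set $R$ that contains each $j$ independently with probability $q_j$.
2. Form the pool $T=S\cup R$.
3. Return $S'\subseteq T$, drawn with probability
$$\mathbb P(S'=s\mid T)\ \propto\ \mu(s)\prod_{j\in s}\frac1{q_j}.\tag{1}$$

If $\mu(s)\propto w^s$ on sets of size $k$, then (1) is the distinct resampling rule of Thams et al. (2021) with weights $w_j/q_j$.

For homogeneous $\mu$, we also consider the *single-element chain*. Here $q$ is a probability vector with positive entries, and $R$ consists of one element drawn from $q$. Steps 2 and 3 are unchanged.

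### 2.3 Relaxation times

In both chains, Bayes' rule shows that (1) is the conditional law of $S$ given $T$ when $S\sim\mu$. The transition operator $f\mapsto\mathbb E[\mathbb E[f(S)\mid T]\mid S]$ is therefore self-adjoint and positive semidefinite on $L^2(\mu)$. Its second eigenvalue is $1-1/t_{\rm rel}$, where
$$t_{\rm rel}=\sup_{f\text{ nonconstant}}\frac{\operatorname{Var}f(S)}{\mathbb E\operatorname{Var}(f(S)\mid T)}.\tag{2}$$
Thus $r$ steps multiply the $\chi^2$-divergence to $\mu$ by at most $e^{-2r/t_{\rm rel}}$. In stationarity, the average of any statistic $f$ over $r$ steps has variance at most $2t_{\rm rel}\operatorname{Var}f(S)/r$.

## 3 Example applications of resampling from a pool

The results of Section 4 apply whenever $g$ and $\bar g$ are log-concave. Throughout, $C$ is the universal constant of Theorem 1.

### 3.1 Domain sparsification for matroid bases

Let $\mu(s)\propto w^s$ on the bases of a matroid of rank $k$, with positive weights $w$. The basis generating polynomial of every matroid is log-concave on the positive orthant (Anari et al., 2018a). Complements of bases are the bases of the dual matroid, so both $g$ and $\bar g$ are log-concave.

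Choose $q_j\ge\min(1,\lambda\pi_j)$ for some $\lambda>0$. Theorem 2 gives
$$t_{\rm rel}\le1+C/\lambda .$$
In particular, a pool of expected size at most $2k$ yields a relaxation time that is bounded independently of the matroid, its rank and its weights. It is enough to know overestimates of the marginals with sum $O(k)$; the pool then has expected size $O(k)$.

### 3.2 Bases-exchange walks

The up-down walk adds a uniformly chosen element from outside the current basis, and then draws a basis of the enlarged set in proportion to $\mu$. This is the single-element chain with $q_j=1/n$, without the steps that propose an element of $S$. Such steps have probability exactly $k/n$. Theorem 3 therefore gives
$$(n-k)\max_{j\in\mathcal J}\pi_j\ \le\ t_{\rm rel}\ \le\ C(n-k)\max_{j\in\mathcal J}\pi_j .$$
If all marginals are $O(k/n)$, the relaxation time is $O(k)$.

The usual bases-exchange walk removes a uniformly chosen element first. It is the up-down walk of the dual matroid, so its relaxation time is within a factor $C$ of
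$$k\max_{j\in\mathcal J}(1-\pi_j).$$

### 3.3 Random forests

Let $\mu(s)\propto w^s$ on all independent sets of a matroid. Then $g$ is log-concave by Anari et al. (2018b) and Brändén and Huh (2020), and $\bar g$ is log-concave by Anari et al. (2021). These papers treat homogenized polynomials, and we set the extra variable equal to one. By Theorem 2, a weighted random forest of a graph $(V,E)$ can be refreshed, with constant relaxation time, inside random subgraphs with $O(|V|)$ edges on average.

### 3.4 Determinantal processes and spanning trees

Strongly Rayleigh distributions have log-concave generating polynomials, and the class is closed under complements (Borcea et al., 2009; Brändén and Huh, 2020). It includes determinantal point processes and uniform spanning trees. For a uniform spanning tree, $\pi_j$ is the effective resistance of edge $j$. The up-down walk thus has relaxation time of order $|E|-|V|+1$ times the largest effective resistance of an edge that is not a bridge.

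## 4 Spectral gaps by resampling

### 4.1 A dimension-free Poincaré inequality

We use two assumptions.

- **(A1)** $\log g$ is concave on $(0,\infty)^n$.
- **(A2)** $\log\bar g$ is concave on $(0,\infty)^n$.

Both are statements about covariances. Let $p$ and $\Sigma$ be the mean and the covariance matrix of the indicator vector $1_S$ under $\mu^w$. For $w>0$,
$$\operatorname{diag}(w)\,\operatorname{Hess}(\log g)(w)\,\operatorname{diag}(w)=\Sigma-\operatorname{diag}(p).$$
The same identity applies to $\bar g$ at $1/w$. Hence (A1) and (A2) give, respectively,
$$\Sigma\preceq\operatorname{diag}(p),\qquad\Sigma\preceq\operatorname{diag}(1-p).\tag{3}$$
By continuity, (3) extends to all $w\ge0$ with $g(w)>0$.

**Theorem 1 (Discrete KLS inequality).** *Assume (A1) and (A2). Then every $h:2^{[n]}\to\mathbb R$ satisfies*
$$\operatorname{Var}h(S)\le C\sum_{j=1}^n\pi_j\,\mathbb E\big(h(S\cup\{j\})-h(S)\big)^2,\tag{4}$$
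*where $C=1.5\cdot10^9$.*

We have not optimized $C$. The proof works with a Poisson pool. The law of this pool has nonnegative curvature, because the curvature is a diagonal matrix minus the covariance of the resample, which (A2) controls. Separately, (A1) gives exponential bounds on the Appell polynomials of the pool. These bounds follow by inserting elements $j$ one at a time, with importance weight $1/\pi_j$.

### 4.2 Relaxation times for arbitrary proposals

In the next two theorems, the lower bounds come from the test functions $1\{j\in S\}$. The upper bounds therefore answer the question from Section 1.

**Theorem 2 (Relaxation time – pool chain).** *Assume (A1) and (A2), and let $\beta=\max_{j\in\mathcal J}\pi_j(1-q_j)/q_j$. The pool chain satisfies*
$$1+\beta\le t_{\rm rel}\le1+C\beta .$$

**Theorem 3 (Relaxation time – single-element chain).** *Assume (A1) and (A2), and let $\mu$ be homogeneous. The single-element chain satisfies*
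$$\max_{j\in\mathcal J}\frac{\pi_j}{q_j}\le t_{\rm rel}\le C\max_{j\in\mathcal J}\frac{\pi_j}{q_j}.$$

### 4.3 The assumption on the complement

Pools of order $k^2$ suffice under (A1) alone. One might therefore hope to remove (A2) from our results. This is not possible.

**Theorem 4 (Failure without (A2)).** *There are constants $c>0$ and $k_0$ with the following property. For every even $k\ge k_0$ and every $\lambda\ge1$, some $k$-homogeneous $\mu$ satisfies (A1), has $0<\lambda\pi_j\le1$ for all $j$, and is such that*

1. *inequality (4) requires a constant of at least $c\sqrt k$;*
2. *the single-element chain with $q=\pi/k$ has $t_{\rm rel}\ge ck^{3/2}$;*
3. *the pool chain with $q=\lambda\pi$ has $t_{\rm rel}\ge ce^{-2\lambda}\sqrt k$.*

For general log-concave polynomials and proposals proportional to the marginals, constant relaxation time thus needs a pool of size $\Omega(k\log k)$.

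## 5 Conclusion and future work

Product-weight resampling refreshes a random basis of any matroid from a pool of linear size, with constant relaxation time. Up to a universal factor, single elements are the only bottlenecks. This property fails for general log-concave polynomials.

Two questions remain. The first is whether, under (A1) and (A2), a pool of size $O(k)$ mixes in $O(\log k)$ rounds from every starting set. A spectral gap does not imply this, and our results do not subsume the worst-case mixing bound of Anari et al. (2022b) for strongly Rayleigh distributions. The second is the best constant in (4). Rank-one matroids show that it is at least $2$.

## Appendix A: Proofs

### A.1 Proof of Theorem 1

The proof uses Lemmas 1–4, which are stated and proved after it.

Delete all elements with $\pi_j=0$. Fix $\varepsilon\in(0,1]$ and put $\theta=\varepsilon\pi$. Let $N$ be independent of $S$, with independent coordinates $N_j\sim\operatorname{Poisson}(\theta_j)$. Then
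$$X=1_S+N$$
is a pool with multiplicities. Let $\nu$ be its law and $\Omega=\{x:\nu(x)>0\}$. A vector $x\in\mathbb N_0^n$ lies in $\Omega$ exactly when $\operatorname{supp}x$ contains a set of positive $\mu$-probability.

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\nu)$, and $|\cdot|$ for the Euclidean norm of a tensor. Quadratic expressions in tensor-valued functions are summed over components. With $e_j$ the unit vectors, define
$$U_jF(x)=F(x+e_j),\qquad D_j=U_j-1,\qquad\nabla_j=\sqrt{\pi_j}\,D_j,$$
$$L=\sum_j\nabla_j^*\nabla_j,\qquad Q(F)=\|LF\|^2-\|\nabla^2F\|^2 .$$
By Lemma 1, $L$ is self-adjoint with compact resolvent, its kernel consists of the constants, and $Q\ge0$. Let $\gamma$ be its smallest positive eigenvalue.

It suffices to show that $\gamma\ge1/C$. Indeed, we can then apply $\operatorname{Var}F(X)\le C\|\nabla F\|^2$ to the bounded function $F(x)=h(\operatorname{supp}x)$ and let $\varepsilon\to0$.

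**Part A (duality).** Put $BF=\nabla L^{-1}(F-\mathbb EF)$, so that $\|B\|\le\gamma^{-1/2}$. On tensor-valued functions, $B$ and $\nabla$ act componentwise and place the new index first. Let $\operatorname{Sym}_d$ be the average over all permutations of the first $d$ indices.

For a symmetric tensor $a$ of order $d$, let $P_a$ be the polynomial of degree at most $d$ with
$$\nabla^dP_a=a,\qquad\mathbb E\nabla^rP_a(X)=0\quad(0\le r<d).$$
This is an Appell polynomial. It exists and is unique, because $P\mapsto(\mathbb E\nabla^rP)_{r\le d}$ is a triangular bijection onto tuples of symmetric tensors. Uniqueness gives $\nabla_jP_a=P_{a_j}$, where $a_j=a(j,\cdot)$.

For $d\ge1$ we have $\mathbb EP_a=0$, and hence $\langle F,P_a\rangle=\langle BF,\nabla P_a\rangle$. Repeating this $d$ times gives $\langle F,P_a\rangle=(\mathbb EB^dF)\cdot a$. Lemma 3 states that $\|P_a\|\le15^d|a|$. Therefore
$$|\operatorname{Sym}_d\mathbb EB^dF|\le15^d\|F\|.\tag{5}$$
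Summing squares over components shows that (5) also holds for tensor-valued $F$.

**Part B (iteration).** Let $f_0$ satisfy $Lf_0=\gamma f_0$ and $\|f_0\|=1$. Write $\bar f_t=f_t-\mathbb Ef_t$. As long as $\|\bar f_t\|^2\ge1/2$, define
$$\rho_t=\frac{\|\bar f_t\|^2}{\langle\bar f_t,L^{-1}\bar f_t\rangle},\qquad f_{t+1}=\sqrt{\rho_t}\,Bf_t,\qquad\delta_t=\|\nabla f_t-\sqrt{\rho_t}\,f_{t+1}\|.$$
Thus $f_t$ has $t$ indices. Let $t_*\le\infty$ be the first $t$ with $\|\bar f_t\|^2<1/2$. The choice of $\rho_t$ gives $\|f_{t+1}\|=\|\bar f_t\|$. Hence $\|f_t\|\le1$ and
$$\|\bar f_t\|^2=1-\sum_{i=1}^t|\mathbb Ef_i|^2 .\tag{6}$$

Let $\mathcal E_t=\|\nabla f_t\|^2$, so that $\mathcal E_0=\gamma$. Expanding the square and using the definition of $Q$, we obtain
$$\delta_t^2=\|\nabla(\bar f_t-\rho_tL^{-1}\bar f_t)\|^2=\mathcal E_t-\rho_t\|\bar f_t\|^2,$$
$$\mathcal E_{t+1}=\rho_t\|\bar f_t\|^2-\rho_tQ(L^{-1}\bar f_t).$$
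Since $Q\ge0$, the sequence $\mathcal E_t$ is nonincreasing, and $\rho_t\|\bar f_t\|^2\le\mathcal E_t\le\gamma$. Also, $\rho_t\ge\gamma$ by the definition of $\gamma$. Summing the differences $\mathcal E_t-\mathcal E_{t+1}$, we conclude that
$$\gamma\le\rho_t\le2\gamma\quad(t<t_*),\qquad\sum_{t<t_*}\big(\delta_t^2+\rho_tQ(L^{-1}\bar f_t)\big)\le\gamma .\tag{7}$$

**Part C (the iteration stops).** Suppose that $t_*=\infty$, and put $F_t=L^{-1}\bar f_t$. Then $\|LF_t\|^2\ge1/2$. By (7),
$$Q(F_t)\to0,\qquad\|(L-\rho_t)F_t\|^2\le\delta_t^2/\gamma\to0 .$$
All three quantities are sums of nonnegative terms over the components of $F_t$. We can therefore choose a rescaled component $\varphi_t$ of $F_t$ with
$$\|L\varphi_t\|=1,\qquad Q(\varphi_t)+\|(L-\rho_t)\varphi_t\|^2\to0 .$$

The functions $\varphi_t$ are centered, and $L^{-1}$ is compact on centered functions. Along a subsequence, $\varphi_t\to\varphi$ and $\rho_t\to\rho>0$. Hence $L\varphi_t\to\rho\varphi$, and $\|\rho\varphi\|=1$. So $\varphi$ is an eigenfunction with eigenvalue $\rho$, and the convergence holds in the graph norm of $L$. Since $Q$ is continuous in that norm, $Q(\varphi)=0$. This contradicts Lemma 1(c).

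Thus $t_*<\infty$, and (6) gives
$$\sum_{t=1}^{t_*}|\mathbb Ef_t|^2>\tfrac12 .\tag{8}$$

**Part D (approximate symmetry).** Put $\xi_t=\delta_t/\sqrt\gamma$, so that $\sum_{t<t_*}\xi_t^2\le1$. Let $\tau_r$ swap the indices in positions $r$ and $r+1$.

For $1\le t<t_*$, the tensor $\nabla f_t=\sqrt{\rho_{t-1}}\,\nabla^2L^{-1}\bar f_{t-1}$ is fixed by $\tau_1$, because the $\nabla_j$ commute. Hence $\|f_{t+1}-\tau_1f_{t+1}\|\le2\xi_t$. Each later step applies a componentwise operator of norm at most $\sqrt2$ and shifts the old indices by one position. Therefore
$$\|f_t-\tau_rf_t\|\le2\cdot2^{(r-1)/2}\xi_{t-r}\qquad(1\le r<t\le t_*).$$
By bubble sort, every permutation of $2d$ positions is a product in which each of $\tau_1,\dots,\tau_{2d-1}$ appears at most $2d$ times. Permutations act as isometries, so
$$\|f_t-\operatorname{Sym}_{2d}f_t\|\le2d\,2^d\sum_{r=1}^{2d-1}\xi_{t-r}\qquad(2d\le t\le t_*).\tag{9}$$

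**Part E (the means are small).** Put $\eta=15\sqrt{2\gamma}$ and
$$y_{t,d}=|\operatorname{Sym}_d\mathbb Ef_t|,\qquad Y_d=\Big(\sum_{t=d}^{t_*}y_{t,d}^2\Big)^{1/2},$$
with $Y_d=0$ for $d>t_*$. For $d\le t\le t_*$, we have $f_t=\kappa B^df_{t-d}$ with a scalar $0<\kappa\le(2\gamma)^{d/2}$. By (5), $y_{t,d}\le\eta^d$.

For $t\ge3d$ we use a finer estimate. The tensor
$$W=\kappa\operatorname{Sym}_d\mathbb EB^d\big(\operatorname{Sym}_{2d}f_{t-d}\big)$$
is symmetric in its first $d$ indices, and also in the next $2d$. By (5) and (9),
$$|\operatorname{Sym}_d\mathbb Ef_t-W|\le\zeta_{t,d}:=\eta^d\,2d\,2^d\sum_{r=1}^{2d-1}\xi_{t-d-r}.$$
Since $\operatorname{Sym}_{2d}\operatorname{Sym}_d=\operatorname{Sym}_{2d}$, Lemma 4 gives $|W|\le9^d(y_{t,2d}+\zeta_{t,d})$. Hence
$$y_{t,d}\le9^dy_{t,2d}+10^d\zeta_{t,d}.$$

Now take $\ell^2$-norms over $t$, using $y_{t,d}\le\eta^d$ for the at most $2d$ values $t<3d$. Since $2d(2d-1)\le4^d$, this gives
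$$Y_d\le9^dY_{2d}+\big(\sqrt{2d}+20^d\,2d(2d-1)\big)\eta^d\le9^dY_{2d}+(100\eta)^d .$$
Iterating over $d=1,2,4,\dots$ yields
$$Y_1\le\sum_{d=1,2,4,\dots}9^{d-1}(100\eta)^d\le\frac19\sum_{d\ge1}(900\eta)^d .$$
If $\eta\le1/1800$, then $Y_1\le1/9$, which contradicts (8). Therefore $450\gamma=\eta^2>1800^{-2}$, and $\gamma>1/C$. ∎

The computation in part (b) of the next lemma is a Bochner identity of the kind used by Boudou et al. (2006).

**Lemma 1 (Curvature of the pool).** *Assume (A2). Let $H^r$ be the Hilbert space of functions on $\Omega$ with $\mathbb E[(1+\sum_jX_j)^rF(X)^2]<\infty$.*

*(a) Each $\nabla_j:H^{r+1}\to H^r$ is bounded. The operator $L$ is self-adjoint with domain $H^2$ and has compact resolvent. Its kernel consists of the constants.*

*(b) $Q(F)\ge0$ for all $F\in H^2$.*

*(c) $Q(\varphi)>0$ for every eigenfunction $\varphi$ of $L$ with a positive eigenvalue.*

*Proof.* Let $\operatorname{Po}$ be the law of $N$. Since $\operatorname{Po}(x-e_j)/\operatorname{Po}(x)=x_j/\theta_j$, we have
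$$\nu(x)=g(x/\theta)\operatorname{Po}(x),\qquad\mathbb P(S=s\mid X=x)=\mu^{x/\theta}(s).$$
So $S$ given $X$ is a product-weight resample, and the normalizing constant is the density of $\nu$ with respect to $\operatorname{Po}$. Let $p(x)$ and $\Sigma(x)$ be the conditional mean and covariance of $1_S$. The same Poisson ratio gives, for $x\in\Omega$,
$$\frac{\nu(x-e_j)}{\nu(x)}=\frac{\mathbb E[N_j\mid X=x]}{\theta_j},\qquad\frac{\nu(x-e_i-e_j)}{\nu(x)}=\frac{\mathbb E[N_iN_j-1_{i=j}N_j\mid X=x]}{\theta_i\theta_j}.\tag{10}$$
Given $X=x$, the vector $N$ has mean $x-p(x)$ and covariance $\Sigma(x)$.

(a) We have $U_j^*F(x)=\nu(x-e_j)F(x-e_j)/\nu(x)$, where the ratio of probabilities is at most $x_j/\theta_j$. Hence $U_j$ and $U_j^*$ are bounded from $H^{r+1}$ to $H^r$. Moreover,
$$L=\sum_j\pi_jU_j^*U_j-\sum_j\pi_j(U_j+U_j^*-1),$$
and the first sum is multiplication by $\varepsilon^{-1}\sum_j(x_j-p_j(x))$. Thus $L$ differs from multiplication by $\varepsilon^{-1}\sum_jx_j$ by a symmetric operator that is bounded from $H^1$ to $H^0$. Such a perturbation has relative bound zero. By the Kato–Rellich theorem, $L$ is self-adjoint on $H^2$, and its graph norm is equivalent to the norm of $H^2$.

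The embedding of $H^2$ into $H^0$ is compact, so the resolvent is compact. Finally, $LF=0$ implies $\nabla F=0$. This forces $F$ to be constant, because $\Omega$ is closed under increasing coordinates.

(b) First let $F$ have finite support, and put $G_j=\nabla_jF$. We have $\nabla_jG_i=\nabla_iG_j$, and constants drop out of commutators. Hence
$$Q(F)=\sum_{i,j}\big\langle[\nabla_j,\nabla_i^*]G_i,G_j\big\rangle=\sum_{i,j}\sqrt{\pi_i\pi_j}\,\big(\langle U_i^*G_i,U_j^*G_j\rangle-\langle U_jG_i,U_iG_j\rangle\big).$$
Let $v_j(x)=F(x)-F(x-e_j)$ if $x-e_j\in\Omega$, and $v_j(x)=0$ otherwise. Shift the summation variable by $e_i+e_j$ in the last inner product, and apply (10). This gives
$$\begin{aligned}\varepsilon^2Q(F)&=\mathbb E\sum_{i,j}v_i(X)v_j(X)\Big(\mathbb E[N_i\mid X]\,\mathbb E[N_j\mid X]-\mathbb E[N_iN_j-1_{i=j}N_j\mid X]\Big)\\&=\mathbb E\big[v(X)^\top\big(\operatorname{diag}(X-p(X))-\Sigma(X)\big)v(X)\big].\end{aligned}$$
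By (3), $\Sigma(x)\preceq\operatorname{diag}(1-p(x))$. Also, $v_j(x)=0$ when $x_j=0$. Therefore
$$\varepsilon^2Q(F)\ge\mathbb E\sum_j(X_j-1)_+\,v_j(X)^2\ge0 .\tag{11}$$
Finitely supported functions are dense in $H^2$, so (11) extends to $H^2$ by Fatou's lemma.

(c) Suppose that $L\varphi=\rho\varphi$ with $\rho>0$ and $\varphi\ne0$, and that $Q(\varphi)=0$. By (11), $\varphi(x)$ depends only on $\operatorname{supp}x$. Let $A$ be an inclusion-maximal support on which $\varphi$ is nonzero. We use the formula
$$L\varphi(x)=\sum_j\pi_j\big(\varphi(x)-\varphi(x+e_j)\big)+\sum_j\pi_j\frac{\nu(x-e_j)}{\nu(x)}\big(\varphi(x)-\varphi(x-e_j)\big).$$
If $A=[n]$, take $x=2\cdot1_A$. Then $L\varphi(x)=0$ and $\varphi(x)\ne0$, a contradiction. Otherwise, take $j\notin A$ and $x=2\cdot1_A+e_j$. Then $\varphi$ vanishes at $x$ and at all its neighbours except $x-e_j\in\Omega$. So $L\varphi(x)\ne0=\varphi(x)$, again a contradiction. ∎

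For homogeneous sets, the next lemma follows from Anari et al. (2019). We prove the general case by a localization argument in the style of Chen and Eldan (2022).

**Lemma 2 (Deletion inequality).** *If a random set $A\subseteq[n]$ has a log-concave generating polynomial $G$, then every $h:2^{[n]}\to\mathbb R$ satisfies*
$$\operatorname{Var}h(A)\le\mathbb E\sum_{j\in A}\big(h(A)-h(A\setminus\{j\})\big)^2 .$$

*Proof.* For $t\in[0,1)$, let $A_t$ keep each element of $A$ independently with probability $t$. Put $V(t)=\mathbb E\operatorname{Var}(h(A)\mid A_t)$.

For $I\subseteq[n]$, let $x_I$ and $y_I$ be the mixed partial derivatives $\partial_I$ of $G(z)$ and of $\mathbb E[h(A)z^A]$ at $z=(1-t,\dots,1-t)$. Omit all $I$ with $x_I=0$. Then $\mathbb P(A_t=I)=t^{|I|}x_I$, and
$$V(t)=\mathbb Eh(A)^2-\sum_It^{|I|}y_I^2/x_I .$$
We have $x_I'=-\sum_{j\notin I}x_{I\cup\{j\}}$, and likewise for $y_I$. Differentiation gives
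$$-V'(t)=\sum_It^{|I|}\sum_{j\notin I}x_{I\cup\{j\}}\Big(\frac{y_{I\cup\{j\}}}{x_{I\cup\{j\}}}-\frac{y_I}{x_I}\Big)^2 .\tag{12}$$

Condition on $A_t=I$. The set $A\setminus I$ then has marginals $p_j=(1-t)x_{I\cup\{j\}}/x_I$, and its generating polynomial is proportional to $(\partial_IG)((1-t)z)$. This polynomial is log-concave, since $\partial_jG(z)=\lim_{c\to\infty}G(z+ce_j)/c$.

Let $v_j$ be the difference in parentheses in (12). It equals $\operatorname{Cov}(h(A),1\{j\in A\})/p_j$ under the conditional law. The Cauchy–Schwarz inequality and the first bound in (3) give
$$\sum_jp_jv_j^2=\operatorname{Cov}\Big(h(A),\sum_{j\in A\setminus I}v_j\Big)\le\Big(\operatorname{Var}h(A)\sum_jp_jv_j^2\Big)^{1/2}.$$
So $\sum_jp_jv_j^2\le\operatorname{Var}(h(A)\mid A_t=I)$. By (12), $-(1-t)V'(t)\le V(t)$, which means that $V(t)/(1-t)$ is nondecreasing. Hence
$$\operatorname{Var}h(A)=V(0)\le\frac{V(t)}{1-t}\le\frac{\mathbb E(h(A)-h(A_t))^2}{1-t}.$$
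Letting $t\to1$ proves the lemma. ∎

**Lemma 3 (Appell polynomials).** *Assume (A1). Every symmetric tensor $a$ of order $d$ satisfies $\|P_a\|\le15^d|a|$.*

*Proof.* For $u\in[0,\infty)^n$ and a polynomial $F$, put $\ell(u)=\sum_j\pi_ju_j$ and
$$\Lambda_u(F)=\sum_s\mu(s)\sum_{A\subseteq s}u^{s\setminus A}\,\mathbb EF(1_A+N).$$
The total mass is $\Lambda_u(1)=g(1+u)$. Let $\mathbb E_u$, $\operatorname{Var}_u$ and $\operatorname{Cov}_u$ refer to the normalized law of $(S,A,N)$, with functions evaluated at $1_A+N$. For $u=0$, the vector $1_A+N$ has law $\nu$.

By (A1), the function $t\mapsto\log g(1+tu)$ is concave. Its slope at zero is $\ell(u)$. Hence
$$g(1+u)\le e^{(1-t)\ell(u)}g(1+tu)\qquad(0\le t\le1).\tag{13}$$

We show by induction on $d$ that, for all $u\ge0$,
$$\Lambda_u(P_a^2)\le15^{2d}e^{3\ell(u)}|a|^2 .\tag{14}$$
The lemma is the case $u=0$. For $d=0$, (14) follows from (13) with $t=0$. Now let $d\ge1$.

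*Variance.* The set $A$ has the log-concave generating polynomial $g(z+u)/g(1+u)$ and is independent of $N$. Apply Lemma 2 to $A$, and apply the Poisson Poincaré inequality $\operatorname{Var}F(N)\le\sum_j\theta_j\mathbb E(D_jF(N))^2$ to $N$. By tensorization of variance,
$$g(1+u)\operatorname{Var}_uF\le\sum_j\Big(\frac{\partial\Lambda_u}{\partial u_j}+\theta_j\Lambda_u\Big)\big((D_jF)^2\big).$$
Here we used that $\partial\Lambda_u/\partial u_j$ sums, with the weights of $\Lambda_u$, over the pairs with $j\in A$, and evaluates its argument at $1_{A\setminus\{j\}}+N$.

Since $\Lambda_u$ is affine in $u_j$, we have $\pi_j\Lambda_{u+e_j/\pi_j}=\partial\Lambda_u/\partial u_j+\pi_j\Lambda_u$. As $\theta_j\le\pi_j$, it follows that
$$g(1+u)\operatorname{Var}_uF\le\sum_j\Lambda_{u+e_j/\pi_j}\big((\nabla_jF)^2\big).$$
Take $F=P_a$. We have $\nabla_jP_a=P_{a_j}$, $\sum_j|a_j|^2=|a|^2$ and $\ell(u+e_j/\pi_j)=\ell(u)+1$. The induction hypothesis gives
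$$\operatorname{Var}_uP_a\le\sigma(u)^2:=15^{2d-2}e^3|a|^2\,\frac{e^{3\ell(u)}}{g(1+u)} .$$
By (13), $\sigma(tu)\le e^{-(1-t)\ell(u)}\sigma(u)$ for $0\le t\le1$.

*Mean.* Let $M=|S\setminus A|$. For $t>0$,
$$\frac{d}{dt}\mathbb E_{tu}P_a=\frac1t\operatorname{Cov}_{tu}(P_a,M).$$
Under $\mathbb E_{tu}$, the generating function of $M$ is $y\mapsto g(1+ytu)/g(1+tu)$. Its logarithm is concave, with slope $t\ell(u)$ at zero. Hence $\operatorname{Var}_{tu}M\le\mathbb E_{tu}M\le t\ell(u)$. Write $\ell=\ell(u)$. Since $\mathbb E_0P_a=0$, the Cauchy–Schwarz inequality gives
$$|\mathbb E_uP_a|\le\sigma(u)\int_0^1e^{-(1-t)\ell}\sqrt{\ell/t}\,dt=\sigma(u)\int_0^{\ell}\frac{e^{-(\ell-y)}}{\sqrt y}\,dy\le3\sigma(u).$$
For the last step, split the integral at $y=1$.

Together, the two bounds give $\mathbb E_uP_a^2\le10\sigma(u)^2$. Since $10e^3<15^2$, this proves (14). ∎

**Lemma 4 (Partial symmetrization).** *Let a tensor $W$ be symmetric in positions $1,\dots,d$ and in positions $d+1,\dots,3d$. Then $|W|\le9^d|\operatorname{Sym}_{2d}W|$.*

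*Proof.* For $A\subseteq[3d]$ with $|A|=d$, let $W_A$ be the image of $W$ under a permutation of $[3d]$ that sends $[d]$ to $A$. The two symmetries make this well defined. For $I\subseteq[3d]$ with $|I|=2d$, let $Z_I$ be the average of $W_A$ over $A\subseteq I$. Each $Z_I$ is a permuted copy of $\operatorname{Sym}_{2d}W$.

For $0\le r,s\le d$, let $W^{(s)}$ be the average of $W_A$ over $|A\cap[d]|=s$, and let $Z^{(r)}$ be the average of $Z_I$ over $|I\cap[d]|=r$. Then $W^{(d)}=W$ and $|Z^{(r)}|\le|\operatorname{Sym}_{2d}W|$.

For a uniform $d$-subset $A$ of such an $I$, the count $|A\cap[d]|$ is hypergeometric. Therefore
$$\binom{2d}{r}Z^{(r)}=\sum_{s\le r}\binom ds\binom d{r-s}W^{(s)} .$$
This is a convolution with the coefficients of $(1+t)^d$. Inverting it gives
$$W=[t^d]\Big((1+t)^{-d}\sum_{r\le d}\binom{2d}rZ^{(r)}t^r\Big),$$
where $[t^d]$ extracts a coefficient. Hence
$$|W|\le|\operatorname{Sym}_{2d}W|\cdot[t^d]\frac{(1+t)^{2d}}{(1-t)^d}.$$
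The last series has nonnegative coefficients. Evaluating it at $t=1/2$ bounds the coefficient of $t^d$ by $2^d(9/2)^d=9^d$. ∎

### A.2 Proof of Theorem 2

Let $F$ be a function of the pool, and put $h(A)=\mathbb EF(A\cup R)$. Then
$$h(A\cup\{j\})-h(A)=\frac1{q_j}\operatorname{Cov}\big(F(A\cup R),1\{j\in R\}\big).$$
This difference vanishes if $q_j=1$. The indicators $1\{j\in R\}$ are independent, so Bessel's inequality gives
$$\sum_{j:\,q_j<1}\frac{q_j}{1-q_j}\big(h(S\cup\{j\})-h(S)\big)^2\le\operatorname{Var}(F(T)\mid S).$$
The terms of (4) with $j\notin\mathcal J$ vanish. Theorem 1 therefore yields
$$\operatorname{Var}\mathbb E[F\mid S]\le C\beta\,\mathbb E\operatorname{Var}(F\mid S)=C\beta\big(\operatorname{Var}F-\operatorname{Var}\mathbb E[F\mid S]\big).$$
Thus $F\mapsto\mathbb E[F\mid S]$ has squared norm at most $C\beta/(1+C\beta)$ on centered functions. Its adjoint is $f\mapsto\mathbb E[f\mid T]$, whose squared norm on centered functions is $1-1/t_{\rm rel}$ by (2). This proves the upper bound.

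For the lower bound, we may assume that $\beta>0$. Let $j$ attain the maximum in the definition of $\beta$. The squared correlation between $1\{j\in S\}$ and $1\{j\in T\}$ is
$$\frac{\pi_j(1-q_j)}{\pi_j(1-q_j)+q_j}=\frac{\beta}{1+\beta}.$$
It is at most $1-1/t_{\rm rel}$, so $t_{\rm rel}\ge1+\beta$. ∎

### A.3 Proof of Theorem 3

Let $\mu$ be $k$-homogeneous. If $|T|=k$, then $T=S$. Conditional expectation minimizes squared error, so
$$\mathbb E\operatorname{Var}(f(S)\mid T)=\min_h\sum_jq_j\,\mathbb E\big(h(S\cup\{j\})-h(S)\big)^2,\tag{15}$$
where $h$ ranges over the set functions that agree with $f$ on sets of size $k$. Applying Theorem 1 to a minimizer gives the upper bound.

For the lower bound, take $j\in\mathcal J$ and $f=h=1\{j\in\cdot\}$. Then $\operatorname{Var}f(S)=\pi_j(1-\pi_j)$, and (15) is at most $q_j(1-\pi_j)$. ∎

### A.4 Proof of Theorem 4

We use three facts from Brändén and Huh (2020).

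- A polynomial $\sum_sa_sx^sy^{k-s}$ with $a_s\ge0$ is Lorentzian if the sequence $a_s/\binom ks$ is log-concave and has no internal zeros.
- Polarization preserves the Lorentzian property. It replaces each power $x^s$ by the average of all squarefree monomials of degree $s$ in a fixed set of new variables, whose number is at least the degree in $x$.
- Lorentzian polynomials are log-concave on the positive orthant.

Write $k=2m$. The polynomial $\sum_{s\le m}\binom{2m}sx^sy^{2m-s}$ is Lorentzian. Polarize $x$ into $m$ variables, which we call special, and $y$ into $2m$ variables. Then replace each variable by the average of a class of $K=\lceil2\lambda\rceil$ new variables. The result is multi-affine, $k$-homogeneous and log-concave. Let $\mu$ be the corresponding distribution. It satisfies (A1), and $0<\pi_j\le1/K$ for all $j$.

Let $h(A)$ be the number of special classes that are disjoint from $A$. Then $m-h(S)$ is a $\operatorname{Binomial}(2m,1/2)$ variable conditioned to be at most $m$. The conditioning event has probability at least $1/2$. Hence $\mathbb Eh(S)^2\le m$, and so $\mathbb Eh(S)\le\sqrt m$. By the central limit theorem, $h(S)/\sqrt{m/2}$ converges in law to the absolute value of a standard normal variable. Thus $\operatorname{Var}h(S)\ge c_0m$ for all large $m$, with a universal $c_0>0$.

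Adding an element changes $h$ only if the element lies in a missing special class, and then by one. The marginals in each class sum to at most one. Therefore
$$\sum_j\pi_j\,\mathbb E\big(h(S\cup\{j\})-h(S)\big)^2\le\mathbb Eh(S)\le\sqrt m .$$
This proves claim 1. Claim 2 follows from the same bound, together with (2) and (15).

For claim 3, note that $q_j\le\lambda/K\le1/2$. Each special class is disjoint from $R$ with the same probability $\omega\ge(1-\lambda/K)^K\ge e^{-2\lambda}$, independently of the other classes. Given $S$, the count $h(T)$ is therefore $\operatorname{Binomial}(h(S),\omega)$. Hence
$$\mathbb E\operatorname{Var}(h(S)\mid T)\le\mathbb E\Big(h(S)-\frac{h(T)}\omega\Big)^2\le\frac{\mathbb Eh(S)}{\omega}\le e^{2\lambda}\sqrt m .$$
By (2), $t_{\rm rel}\ge c_0e^{-2\lambda}\sqrt m$. ∎
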